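\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\OO}{\mathbf{O}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Global well-posedness and invariant measures for two-dimensional
Navier-Stokes equations with noise rougher than space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
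This article concerns the incompressible Navier-Stokes equations on the
two-dimensional torus with an additive noise that is $\kappa$ spatial
derivatives rougher than space-time white noise. For every
$\kappa\in[0,1/2)$, every viscosity, and every noise intensity we prove that
solutions are global, that all their moments are bounded uniformly in time,
and that there is an invariant measure with stretched exponential tails.
The earlier global results known to us end at $\kappa=0$. The proof subtracts
from the solution an Ornstein-Uhlenbeck process that is transported by a
truncated nonlinearity. The remainder then satisfies a linear one-step
Lyapunov inequality.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

The subject of this article is the large time behaviour of two-dimensional
stochastic Navier-Stokes equations whose solutions have infinite energy.
If the noise is regular enough for the solution to be a function, then global
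existence and invariant measures are obtained from the energy inequality; see,
e.g., Flandoli~\cite{Fl} and Kuksin \& Shirikyan~\cite{KS}. For space-time
white noise the solution is only a distribution, but there is an explicit
Gaussian invariant measure. Da Prato \& Debussche~\cite{DD} used it to
construct global solutions for almost every initial value, and
Zhu \& Zhu~\cite{ZZ} reached every initial value through the strong Feller
property. Hairer \& Rosati~\cite{HR} gave a pathwise proof of global existence
for space-time white noise plus a slightly more regular perturbation. Their
proof needs no invariant measure. It uses that the solution of the linear
equation is logarithmically correlated, and it gives a double exponential
growth bound. Hairer \& Zhao~\cite{HZ} obtained time-uniform bounds and an
invariant measure for noises of the same regularity as space-time white noise,
provided that the intensity at high frequencies is sufficiently small.

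None of these results covers a noise which is rougher than space-time white
noise by a positive number of derivatives, although the local theory remains
available there. To our knowledge it has been open whether the local solutions
are global, however small this number is. We answer this question
affirmatively up to half a derivative. We also obtain time-uniform bounds
without any smallness condition; see Theorem~\ref{thm:main} and
Corollary~\ref{cor:final} below.

We describe the result for a concrete family of noises. Let
$\T^2=(\R/2\pi\Z)^2$, let $\Pi$ be the Leray projection onto divergence-free
vector fields of mean zero, let $\nu,a\in(0,\infty)$, $\kappa\in[0,1/2)$, let
$\xi$ be an $\R^2$-valued space-time white noise, and consider
\begin{equation}
\label{eq:intro}
  \partial_t u+\Pi(u\cdot\nabla u)=\nu\Delta u+a\,(-\Delta)^{\kappa/2}\,\Pi\xi .
\end{equation}
The solution of the corresponding linear equation does not belong to
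$H^{-\kappa}$. Let $\kappa<\alpha<\beta<1/2$ and let $u_0$ belong to the
H\"older-Besov space $\C^{-\alpha}$. Corollary~\ref{cor:final} shows that the
solutions with regularized noise and regularized initial value converge almost
surely in $C([0,\infty);\C^{-\alpha})$ to a global solution $u$
of~\eqref{eq:intro}. It also provides $C,\vartheta\in(0,\infty)$ and a function
$\Phi\colon\C^{-\alpha}\to[0,\infty)$ such that
\begin{equation}
\label{eq:intro_bound}
  \Big(\E\Big[\sup_{s\in[t,t+1]}\|u_s\|_{H^{-\beta}}^m\Big]\Big)^{1/m}
  \le C\big(e^{-\nu t/2}\,\Phi(u_0)+m^{\vartheta}\big)
  \qquad (t\ge0,\ m\ge1).
\end{equation}
In particular, $\|u_t\|_{H^{-\beta}}$ almost surely grows at most like
$(\log t)^{\vartheta}$. The solutions form a Feller Markov family which has an
invariant probability measure.

The difficulty can be seen heuristically as follows. Let $O$ be the
Ornstein-Uhlenbeck process that solves the linear equation, and let $v=u-O$.
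The energy balance of $v$ contains the term $\langle v\cdot\nabla O,v\rangle$.
After the dissipation has been used, the part of $O$ at the dyadic frequency
$N$ contributes $N^{2\kappa}\|v\|_{L^2}^2$. Frequencies above some power of
$\|v\|_{L^2}$ can be treated perturbatively. The sum over the remaining
frequencies gives a logarithm of $\|v\|_{L^2}$ if $\kappa=0$. If $\kappa>0$ it
gives a power, and the resulting differential inequality allows blow-up.

Our approach resembles the method of Becker \& Jentzen~\cite{BJ}, who study
explicit schemes for stochastic Ginzburg-Landau equations. They subtract an
Ornstein-Uhlenbeck process and truncate the nonlinearity at a small power of
the resolution parameter. The retained part is compatible with a
Lyapunov-type estimate in $L^p$ for an even integer $p$. The discarded part is
polynomially small by a Chebyshev-type inequality. A one-step inequality is
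then iterated. We make a similar splitting at each frequency $N$ of the noise,
with a truncation in frequency instead of amplitude. The $N$-th dyadic block of
$O$ is replaced by the solution of
\begin{equation}
\label{eq:intro_Y}
  dY^N=\Big[\Delta Y^N-\Pi\big((S_{\sqrt N}\,w)\cdot\nabla Y^N\big)
  -\Lambda\sqrt N\,\|w\|_{H^1}Y^N\Big]dt+(\text{noise at frequency }N),
\end{equation}
where $w$ is the finite-energy part of the solution and $S_{\sqrt N}$ keeps the
frequencies up to $\sqrt N$. Transport by a divergence-free field preserves
$L^p$-norms, and the artificial damping dominates the strain of the truncated
field. Hence $Y^N$ has essentially the size $N^\kappa$, however large $w$ is.
The discarded part of the nonlinearity and the artificial damping both enter
the equation for $w$. Each has $H^{-1}$-norm of order roughly
$N^{\kappa-1/2}\|w\|_{H^1}$, so the viscosity absorbs them when $\kappa<1/2$.

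Several ingredients are borrowed. Letting a high-frequency random term
evolve under a linear equation built from lower frequencies of the solution
goes back to Bringmann~\cite{Br} and Deng et al.~\cite{DNY}. Stochastic objects
adapted to a large background field are used for global bounds in
Bringmann \& Cao~\cite{BC}. Artificially damped Ornstein-Uhlenbeck processes
appear in Crauel \& Flandoli~\cite{CF}. Our Lyapunov function, and the splitting
of the noise into a low-frequency part treated by It\^o's formula and a small
high-frequency part, are modelled on~\cite{HZ}. The local theory is of the type
introduced in~\cite{DD}, and the blow-up criterion is proved by Leray's
argument~\cite{Le}. The new step is the construction~\eqref{eq:intro_Y} together
with the linear energy inequality that it yields.

Equation~\eqref{eq:intro} is scaling subcritical for all $\kappa<1$. We do not
treat $\kappa\in[1/2,1)$, where the product of $O$ with the remainder is no
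longer classically defined, and we do not address uniqueness of the invariant
measure. In contrast to~\cite{HR}, our argument uses It\^o calculus, and the
exceptional null set may depend on the initial value.

Section~\ref{sec:a_priori} proves the one-step inequality for regularized
noise. Section~\ref{sec:pathwise} contains the deterministic local theory.
These are combined in Section~\ref{sec:main} under abstract hypotheses on the
noise, and Section~\ref{sec:examples} checks the hypotheses for a class of
noises which includes that of~\eqref{eq:intro}.

\subsection{Notation}

The torus carries the normalized Lebesgue measure. Let $\D=\{1,2,4,\ldots\}$.
The letters $K,L,M,N,n$ denote elements of $\D$, and
$\mu(M,N)=\min\{M/N,N/M\}$. Fix a smooth radial function
$\chi\colon\R^2\to[0,1]$ with $\chi(k)=1$ for $|k|\le1$ and $\chi(k)=0$ for
$|k|\ge2$. For $R>0$ let $S_R$ be the Fourier multiplier with symbol
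$\chi(k/R)$. Put $P_1=S_1$ and $P_N=S_N-S_{N/2}$ for $N\ge2$. These operators
are uniformly bounded on $L^p$, $p\in[1,\infty]$. If $f$ has mean zero, then
$P_Nf$ has spectrum in $\{N/2<|k|<2N\}$.

For a vector field $f$ we write $\|f\|_p^p=\sum_{i=1}^2\int|f_i|^p$, and
$\|f\|_\infty$ is the supremum norm. For $s\in\R$ let $H^s$ and $\C^s$ be the
completions of the real, divergence-free, mean-zero trigonometric polynomials
under the norms
\[
  \|f\|_{H^s}^2=\sum_{k\ne0}|k|^{2s}|\hat f(k)|^2,
  \qquad
  \|f\|_{\C^s}=\sup_N N^s\|P_Nf\|_\infty .
\]
We put $(\I f)_t=\int_0^te^{(t-s)\Delta}f_s\,ds$. The heat semigroup is strongly
continuous on these spaces, and for $t>0$, $\gamma\ge0$, $\gamma'>0$ we have
\begin{equation}
\label{eq:heat}
  \|e^{t\Delta}f\|_{\C^{s+\gamma}}\le Ct^{-\gamma/2}\|f\|_{\C^s},
  \qquad
  \|e^{t\Delta}f\|_{\infty}\le Ct^{-\gamma'/2}\|f\|_{\C^{-\gamma'}} .
\end{equation}
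Let $B(f,g)=\Pi(f\cdot\nabla g)=\Pi\operatorname{div}(f\otimes g)$. We write
$B=B^\circ+B^\diamond$, where $B^\circ(f,g)$ is the sum of $B(P_Mf,P_Ng)$ over
the pairs with $\mu(M,N)\ge1/4$ and $B^\diamond(f,g)$ is the sum over the other
pairs. For $\beta\in(0,1/2)$, Bony's paraproduct estimates (see, e.g.,
Section~2.8 in Bahouri et al.~\cite{BCD}) give
\begin{align}
  \|B^\diamond(f,g)\|_{\C^{-1-2\beta}}
  &\le C\|f\|_{\C^{-\beta}}\|g\|_{\C^{-\beta}},\label{eq:P1}\\
  \|B^\diamond(f,g)\|_{\C^{-1-\beta}}
  &\le C\|f\|_{\infty}\|g\|_{\C^{-\beta}},\label{eq:P2}\\
  \|B^\circ(f,g)\|_{\C^{-1}}
  &\le C\|f\|_{\C^{1/2}}\|g\|_{\C^{-\beta}},\label{eq:P3}\\
  \|B^\diamond(f,g)\|_{H^{-3/2}}+\|B^\circ(f,g)\|_{H^{-1}}
  &\le C\|f\|_{H^{1/2}}\|g\|_{\C^{-\beta}},\label{eq:P4}\\
  \|B^\diamond(f,g)\|_{H^1}
  &\le C\big(\|f\|_\infty\|g\|_{H^2}+\|f\|_{H^2}\|g\|_\infty\big).\label{eq:P5}
\end{align}
The same bounds hold with $f$ and $g$ exchanged on the left-hand sides.

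\section{A priori bounds}
\label{sec:a_priori}

\subsection{Setting}
\label{sec:a_priori_setting}

Let $0\le\kappa<\alpha<\beta<1/2$, $q=2/(1-\beta)$, $A\in(1/2+\alpha,1)$, and let
$p$ be a positive even integer with $\alpha+2/p\le\beta$. Put
$\|f\|_V=\sup_NN^{-\alpha}\|P_Nf\|_p$. By Bernstein's inequality,
\begin{equation}
\label{eq:embed}
  \|f\|_{\C^{-\beta}}+\|f\|_{H^{-\beta}}\le C\|f\|_V,\qquad
  \|f\|_V\le C\|f\|_{\C^{-\alpha}},\qquad
  \|f\|_{\C^{-\alpha}}\le C\|f\|_\infty .
\end{equation}
Let $(\xi^j)_{j\in\N}$ be independent standard Brownian motions with respect to
a normal filtration $(\mathcal F_t)_{t\ge0}$. Let $W=\sum_j\sigma_j\xi^j$, where
the $\sigma_j$ are deterministic, real, divergence-free, mean-zero vector
fields with
\begin{equation}
\label{eq:H1}
  \sup_N\,N^{-2-2\kappa}\sum_j\|P_N\sigma_j\|_\infty^2<\infty .
\end{equation}
For $n,K\in\D$ put $W^\lo=S_KS_nW$ and $W^\hi=S_nW-W^\lo$. Let $\eta\in(0,1)$,
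$u_0\in H^2$, and let $y\in H^2$ be a trigonometric polynomial with
$\|y\|_V<\eta$. Let $u,Z,X$ solve
\begin{align}
  du&=[\Delta u-B(u,u)]\,dt+S_n\,dW, & u|_{t=0}&=u_0,\label{eq:un}\\
  dZ&=[\Delta Z-B(Z,Z)]\,dt+dW^\hi, & Z_0&=y,\notag\\
  dX&=\Delta X\,dt+dW^\hi, & X_0&=y.\notag
\end{align}
The noises here are smooth and finite dimensional. It is classical that for
such noises and initial values in $H^2$ the two-dimensional Navier-Stokes
equations have unique adapted solutions in $C([0,\infty);H^2)$, which form a
Markov family (see, e.g., Chapter~2 in~\cite{KS}).

In this section $C,c\in(0,\infty)$ depend only on $\kappa,\alpha,\beta,A,p$ and
the supremum in~\eqref{eq:H1}. The constants $C_\eta,c_\eta$ may also depend
on $\eta$. None of them depends on $n$, $K$, $u_0$, or $y$.

\subsection{A nonlinearity-truncated Ornstein-Uhlenbeck process}

The choice of the truncation level rests on the two elementary bounds
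\begin{equation}
\label{eq:trunc}
  \|\nabla S_{\sqrt N}\,w\|_\infty\le C\sqrt N\,\|w\|_{H^1},
  \qquad
  \|w-S_{\sqrt N}\,w\|_2\le N^{-1/2}\|w\|_{H^1}.
\end{equation}
The next lemma consists of variants of well-known estimates (cf., e.g.,
Planchon~\cite{Pl} and Section~2.10 in~\cite{BCD}).

\begin{lemma}
\label{lem:blocks}
In the setting of Section~\ref{sec:a_priori_setting} there are
$c_0,C_0\in(0,\infty)$ with the following properties.
\begin{enumerate}[(i)]
\item Every real function $g$ with spectrum in $\{M/2<|k|<2M\}$ satisfies
$\int g^{p-1}\Delta g\le-c_0M^2\int g^p$.
\item Let $w,f\in H^2$, $N\in\D$, $\ell>0$, $b=S_{\sqrt N}\,w$, and suppose that
$\|P_Lf\|_p\le\ell\,\mu(L,N)^A$ for all $L$. Then for all $M$ we have
\[
  \|P_MB(b,f)-b\cdot\nabla P_Mf\|_p\le C_0\sqrt N\,\|w\|_{H^1}\,\ell\,\mu(M,N)^A .
\]
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
The field $G=\nabla\Delta^{-1}g$ satisfies $\operatorname{div}G=g$ and
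$\|G\|_p\le CM^{-1}\|g\|_p$. Integration by parts and H\"older's inequality give
\[
  \int g^p=-(p-1)\int g^{p-2}\,\nabla g\cdot G
  \le CM^{-1}\Big(\int g^{p-2}|\nabla g|^2\Big)^{1/2}\Big(\int g^p\Big)^{1/2}.
\]
Since $\int g^{p-1}\Delta g=-(p-1)\int g^{p-2}|\nabla g|^2$, this proves~(i).

For~(ii) put $f_L=P_Lf$ and $Q_L=P_MB(b,f_L)-b\cdot\nabla P_Mf_L$. The operator
$P_M\Pi$ is the convolution over $\R^2$ with $M^2h(M\,\cdot)$ for a fixed
matrix-valued Schwartz function $h$. Since $\Pi f_L=f_L$, we have
\[
  Q_L(x)=\int_{\R^2}M^2h(Mx')\,\big[(b(x-x')-b(x))\cdot\nabla f_L(x-x')\big]\,dx'.
\]
Hence $\|Q_L\|_p\le C(L/M)\|\nabla b\|_\infty\|f_L\|_p$. If $L\ge16M$, then
$P_Mf_L=0$ and $P_MB(S_{L/8}b,f_L)=0$, so that
\[
  \|Q_L\|_p\le CM\|b-S_{L/8}b\|_\infty\|f_L\|_p
  \le C(M/L)\|\nabla b\|_\infty\|f_L\|_p .
\]
Thus $\|Q_L\|_p\le C\mu(M,L)\|\nabla b\|_\infty\|f_L\|_p$ for all $L$. We sum over
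$L$ and use~\eqref{eq:trunc}, the inequality $\mu(L,N)\le\mu(M,N)/\mu(M,L)$, and
the bound $\sum_L\mu(M,L)^{1-A}\le C$. This proves~(ii).
\end{proof}

We now fix the remaining parameters. Put $\Lambda=2C_0$. Since $P_MP_N=0$ for
$\mu(M,N)<1/2$ and since $A>\alpha$, there are constants $C_1,C_2$ with
\[
  \|P_MP_Nf\|_p\le C_1\|f\|_VN^\alpha\mu(M,N)^A,
  \qquad
  \sum_NN^\alpha\mu(M,N)^A\le C_2M^\alpha .
\]
Fix a step size $T\ge1$ with $4C_1C_2e^{-c_0T/4}\le1/2$. Note that $T$ does not
depend on $\eta$.

Choose $n'\in\D$ with $n'\ge2n$ and $S_{n'}y=y$, so that $X=\sum_{N\le n'}P_NX$.
In the rest of this section $N$ ranges over the finite set $\{N\le n'\}$. For
unknowns $(z^N)_N$ and $\zeta$ define
\begin{gather*}
  Y^N=P_NX+z^N,\quad Y=\sum_NY^N,\quad r=\zeta+\sum_Nz^N,\quad
  U=Z+r,\quad w=u-U,\\
  F^N=B(S_{\sqrt N}\,w,Y^N)+\Lambda\sqrt N\,\|w\|_{H^1}Y^N,
  \qquad F=\sum_NF^N,
\end{gather*}
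and consider the system
\begin{equation}
\label{eq:system}
  (\partial_t-\Delta)z^N=-F^N,\qquad
  (\partial_t-\Delta)\zeta=-B^\diamond(r,U)-B^\diamond(Z,r),\qquad
  z^N_0=\zeta_0=0 .
\end{equation}
The right-hand sides are continuous in time and locally Lipschitz from $H^2$ to
$H^1$ in the unknowns. Picard iteration therefore gives a unique adapted
solution, continuous in $H^2$, up to the time $\tau_{\max}\in(0,\infty]$ at
which its $H^2$-norm blows up. By construction,
\begin{gather}
  dY^N=[\Delta Y^N-F^N]\,dt+P_N\,dW^\hi,\qquad Y^N_0=P_Ny,\label{eq:YN}\\
  U=Y+(Z-X)+\zeta,\qquad r=Y-X+\zeta .\label{eq:Ur}
\end{gather}
For all $M\in\D$ put
\[
  \ell^{M,N}_t=4C_1\eta\,e^{-c_0t/4}N^\alpha\mu(M,N)^A,
  \qquad
  \rho^{M,N}_t=\big(\|P_MY^N_t\|_p/\ell^{M,N}_t\big)^p .
\]
Then $\rho^{M,N}_0\le4^{-p}$. Since $\|P_Mf\|_p\le CM^{-1}\|f\|_{H^2}$ and $A<1$,
the supremum $\rho_t=\sup_{M,N}\rho^{M,N}_t$ is attained and is continuous on
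$[0,\tau_{\max})$. Define the stopping time
\[
  \tau=T\wedge\tau_{\max}\wedge
  \inf\big\{t<\tau_{\max}\colon\rho_t\ge1\text{ or }\|\zeta_t\|_\infty\ge\eta^{5/4}\big\}.
\]

\begin{lemma}
\label{lem:Y}
In the setting of Section~\ref{sec:a_priori_setting} we have
$\tau<\tau_{\max}$, and for all $t\in[0,\tau]$,
\begin{equation}
\label{eq:Ybounds}
  \|Y^N_t\|_\infty\le C\eta N^\beta,\qquad
  \|Y^N_t\|_{H^{-1}}\le C\eta N^{\alpha-A},\qquad
  \|Y_t\|_V\le4C_1C_2\,\eta\,e^{-c_0t/4}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:Y}]
For $t<\tau$ we have $\|P_MY^N_t\|_p\le\ell^{M,N}_t$. Since $2/p<A<1$,
\[
  \sum_MM^{2/p}\mu(M,N)^A\le CN^{2/p},
  \qquad
  \sum_MM^{-1}\mu(M,N)^A\le CN^{-A}.
\]
Together with Bernstein's inequality and the definition of $C_2$, this
gives~\eqref{eq:Ybounds} for $t<\tau$.

In particular, $Y^N,z^N,\zeta,r,U,w$ are bounded in $L^\infty$ on $[0,\tau)$ by a
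finite number, which may depend on the path and on $n'$. Moreover,
\[
  \|B(S_{\sqrt N}\,w,Y^N)\|_{H^1}\le CN\|w\|_2\|Y^N\|_{H^2},
  \qquad
  \|f\|_{H^1}^2\le\|f\|_2\|f\|_{H^2}.
\]
By these bounds and~\eqref{eq:P5}, the $H^1$-norms of the right-hand sides
of~\eqref{eq:system} grow at most linearly in the $H^2$-norms of the unknowns on
$[0,\tau)$. Gronwall's inequality with the kernel $(t-s)^{-1/2}$ shows that the
unknowns stay bounded in $H^2$ on $[0,\tau)$. Hence $\tau<\tau_{\max}$,
and~\eqref{eq:Ybounds} extends to $t=\tau$ by continuity.
\end{proof}

\subsection{A priori bounds based on It\^o's formula in $L^p$}

The following lemma is the central estimate. It requires no bound on $w$.

\begin{lemma}
\label{lem:barrier}
In the setting of Section~\ref{sec:a_priori_setting} we have
\[
  \P(\rho_\tau=1)\le C_\eta\exp\big(-c_\eta K^{2(\alpha-\kappa)}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:barrier}]
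By enlarging $C_\eta$ we may suppose that $K$ exceeds any given constant
depending on $\eta$. Fix $M,N$ and write $f=P_MY^N$, $\ell=\ell^{M,N}$,
$\varrho=\rho^{M,N}$, $b=S_{\sqrt N}\,w$. By~\eqref{eq:YN}, the finite
dimensional process $f$ satisfies
\[
  df=\big[\Delta f-b\cdot\nabla f-Q-\Lambda\sqrt N\,\|w\|_{H^1}f\big]dt
  +\sum_j\tilde\sigma_j\,d\xi^j
\]
on $[0,\tau]$, where $Q=P_MB(b,Y^N)-b\cdot\nabla f$ and
$\tilde\sigma_j=P_MP_N(1-S_K)S_n\sigma_j$. Item~(ii) of Lemma~\ref{lem:blocks}
gives
\begin{equation}
\label{eq:Q}
  \|Q\|_p\le C_0\sqrt N\,\|w\|_{H^1}\,\ell
  \qquad\text{on }[0,\tau].
\end{equation}
All $\tilde\sigma_j$ vanish unless $N\ge K$ and $\mu(M,N)\ge1/2$. In that
case~\eqref{eq:H1} shows that
\begin{equation}
\label{eq:noise_ratio}
  \ell_t^{-2}\sum_j\|\tilde\sigma_j\|_p^2\le C_\eta M^2N^{-2(\alpha-\kappa)}
  \qquad(t\le T).
\end{equation}

By It\^o's formula,
$\varrho_{t\wedge\tau}=\varrho_0+\int_0^{t\wedge\tau}\Gamma_s\,ds+\mathcal M_t$
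for a drift $\Gamma$ and a continuous local martingale $\mathcal M$. Since $b$
is divergence-free, $\int f_i^{p-1}\,b\cdot\nabla f_i=0$. Item~(i) of
Lemma~\ref{lem:blocks} and H\"older's inequality thus give, whenever $f\ne0$,
\[
  \Gamma\le p\varrho\bigg[\frac{c_0}4-c_0M^2-\Lambda\sqrt N\,\|w\|_{H^1}
  +\frac{\|Q\|_p}{\|f\|_p}
  +\frac{p-1}2\,\frac{\sum_j\|\tilde\sigma_j\|_p^2}{\|f\|_p^2}\bigg].
\]
Suppose that $\varrho\ge2^{-p}$, that is, $\|f\|_p\ge\ell/2$. By~\eqref{eq:Q} and
$\Lambda=2C_0$, the third and fourth terms in the bracket have a nonpositive
sum. By~\eqref{eq:noise_ratio}, the last term is at most $c_0M^2/4$ for large
$K$. With $c_1=\min\{1/4,\,p\,2^{-p-1}c_0\}$ we obtain
\begin{equation}
\label{eq:drift}
  \Gamma_t\le-c_1M^2\qquad\text{whenever }t\le\tau\text{ and }\varrho_t\ge2^{-p}.
\end{equation}

Since $\varrho\le1$ on $[0,\tau]$, inequality~\eqref{eq:noise_ratio} also gives
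$d\langle\mathcal M\rangle_t\le C_\eta M^2N^{-2(\alpha-\kappa)}dt$. By the
exponential martingale inequality, the oscillation of $\mathcal M$ on a given
interval of length $M^{-2}$ exceeds $c_1$ with probability at most
$2\exp(-c_\eta N^{2(\alpha-\kappa)})$. Let $\Omega_1$ be the event that, for all
$M,N$, the oscillation is at most $c_1$ on each of the intervals
$[iM^{-2},(i+1)M^{-2}]$, $0\le i\le TM^2$. Then
\[
  \P(\Omega_1^c)\le C\sum_{N\ge K}N^2\exp\big(-c_\eta N^{2(\alpha-\kappa)}\big),
\]
which has the asserted form after a change of the constants.

It remains to show that $\rho_\tau<1$ on $\Omega_1$. Otherwise
$\varrho_\tau=1$ for some pair $(M,N)$. Let $s$ be the last time before $\tau$
with $\varrho_s=2^{-p}$. Then~\eqref{eq:drift} yields
\[
  \tfrac34\le\varrho_\tau-\varrho_s
  \le-c_1M^2(\tau-s)+c_1\big(M^2(\tau-s)+2\big)\le\tfrac12 ,
\]
a contradiction.
\end{proof}

\subsection{A priori bounds based on the energy balance}

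We have $B(u,u)=B(u,w)+B(w,U)+B(U,U)$ and $B(U,U)-B(Z,Z)=B(r,U)+B(Z,r)$. Together
with~\eqref{eq:system} and~\eqref{eq:Ur}, this shows that on $[0,\tau]$
\begin{equation}
\label{eq:wr}
  dw=[\Delta w-B(u,w)-g]\,dt+dW^\lo,\qquad \partial_tr=\Delta r-h,
\end{equation}
with $w_0=u_0-y$ and $r_0=0$, where
\begin{align*}
  g&=[B(w,Y)-F]+B(w,Z-X+\zeta)+B^\circ(r,U)+B^\circ(Z,r),\\
  h&=F+B^\diamond(r,U)+B^\diamond(Z,r).
\end{align*}
Put $\mathcal E=\|w\|_2^2+\|r\|_{H^{-1/2}}^2$ and
$\mathcal D=\|w\|_{H^1}^2+\|r\|_{H^{1/2}}^2$, so that $\mathcal E\le\mathcal D$.
Define the event
\[
  \G=\Big\{\sup_{t\le T}\|X_t\|_{\C^{-\beta}}\le\eta^{3/4},\quad
  \sup_{t\le T}\|Z_t-X_t\|_\infty\le\eta^{5/4}\Big\}.
\]

\begin{lemma}
\label{lem:forcing}
In the setting of Section~\ref{sec:a_priori_setting} we have, on $\G$ and for
all $t\in[0,\tau]$,
\[
  \|\zeta_t\|_\infty\le C\eta^{3/2},
  \qquad
  \|g_t\|_{H^{-1}}+\|h_t\|_{H^{-3/2}}\le C\eta^{3/4}\,\mathcal D_t^{1/2}.
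\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:forcing}]
By~\eqref{eq:embed}, \eqref{eq:Ur}, \eqref{eq:Ybounds}, and the definitions of
$\tau$ and $\G$, the $\C^{-\beta}$-norms of $Y,Z,U,r$ are at most $C\eta^{3/4}$ on
$[0,\tau]$. Hence~\eqref{eq:heat} and~\eqref{eq:P1} give
\[
  \|\zeta_t\|_\infty\le C\eta^{3/2}\int_0^t(t-s)^{-1/2-\beta}\,ds\le C\eta^{3/2}.
\]
Next, \eqref{eq:trunc} and~\eqref{eq:Ybounds} imply that
\begin{align}
  \|B(w,Y)-F\|_{H^{-1}}
  &\le\sum_N\Big(C\|w-S_{\sqrt N}\,w\|_2\|Y^N\|_\infty
  +\Lambda\sqrt N\,\|w\|_{H^1}\|Y^N\|_{H^{-1}}\Big)\notag\\
  &\le C\eta\|w\|_{H^1}\sum_N\big(N^{\beta-1/2}+N^{1/2+\alpha-A}\big)
  \le C\eta\|w\|_{H^1}.\label{eq:discarded}
\end{align}
Moreover, $\|B(w,Z-X+\zeta)\|_{H^{-1}}\le C\eta^{5/4}\|w\|_2$. By~\eqref{eq:P4},
the $B^\circ$-terms of $g$ in $H^{-1}$ and the $B^\diamond$-terms of $h$ in
$H^{-3/2}$ are bounded by $C\eta^{3/4}\|r\|_{H^{1/2}}$. Finally, \eqref{eq:P4}
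and~\eqref{eq:discarded} give
\[
  \|F\|_{H^{-3/2}}\le\|B(w,Y)\|_{H^{-3/2}}+\|B(w,Y)-F\|_{H^{-1}}
  \le C\eta^{3/4}\|w\|_{H^1}.
\]
Adding these bounds proves the lemma.
\end{proof}

For an interval $J$ we write
\[
  \mathcal N_J(u)=\sup_{t\in J}\|u_t\|_{H^{-\beta}}
  +\Big(\int_J\|u_t\|_{\C^{-\beta}}^q\,dt\Big)^{1/q}.
\]
Our Lyapunov function is
\begin{equation}
\label{eq:Phi}
  \Phi(f)=\inf\big\{\|\tilde f\|_2\colon\tilde f\in H^2,\ \|f-\tilde f\|_V<\eta\big\},
  \qquad f\in\C^{-\alpha}.
\end{equation}
It is finite because $H^2$ is dense in $\C^{-\alpha}$. It is upper semicontinuous
because the constraint is open.

\begin{proposition}[One-step inequality]
\label{prop:one_step}
In the setting of Section~\ref{sec:a_priori_setting} there is $\eta_0>0$,
independent of $n,K,u_0,y$, with the following property. If $\eta\le\eta_0$, then
outside an event of probability at most
$\P(\G^c)+C_\eta\exp(-c_\eta K^{2(\alpha-\kappa)})$ we have
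\[
  \Phi(u_T)\le e^{-T/2}\|u_0-y\|_2+CK^2,
  \qquad
  \mathcal N_{[0,T]}(u)\le C\big(\|u_0-y\|_2+K^2\big).
\]
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:one_step}]
For small $\eta$, Lemma~\ref{lem:forcing} gives $\|\zeta_\tau\|_\infty<\eta^{5/4}$
on $\G$. Since $\tau<\tau_{\max}$, it follows that $\tau=T$ on
$\G\cap\{\rho_\tau<1\}$.

By~\eqref{eq:H1} we have $\sum_j\|S_KS_n\sigma_j\|_2^2\le CK^{2+2\kappa}\le CK^3$.
We apply It\^o's formula to~\eqref{eq:wr} and use $\langle B(u,w),w\rangle=0$. For
$t\le\tau$ this gives
\[
  e^t\mathcal E_t\le\mathcal E_0+\mathcal L_t+\int_0^te^s\Big[\mathcal E_s-2\mathcal D_s
  +2\mathcal D_s^{1/2}\big(\|g_s\|_{H^{-1}}+\|h_s\|_{H^{-3/2}}\big)+CK^3\Big]ds,
\]
where $\mathcal L_t=2\int_0^{t\wedge\tau}e^s\langle w_s,dW^\lo_s\rangle$. By
Lemma~\ref{lem:forcing}, for small $\eta$ the bracket is at most
$-\mathcal D_s/2+CK^3$ on $\G$. Furthermore,
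$\langle\mathcal L\rangle_t\le CK^3\int_0^{t\wedge\tau}e^s\mathcal D_s\,ds$. The
exponential martingale inequality therefore shows that, with probability at
least $1-e^{-cK}$,
\[
  \mathcal L_t\le\frac14\int_0^{t\wedge\tau}e^s\mathcal D_s\,ds+K^4
  \qquad\text{for all }t\ge0 .
\]
We combine this with Lemma~\ref{lem:barrier} and note that $2(\alpha-\kappa)<1$.
Outside an event of the stated probability, $\G$ occurs, $\tau=T$, and
\begin{equation}
\label{eq:energy}
  e^t\|w_t\|_2^2+\frac14\int_0^t\|w_s\|_{H^1}^2\,ds\le\|u_0-y\|_2^2+CK^4
  \qquad(t\le T).
\end{equation}

By~\eqref{eq:Ur}, \eqref{eq:Ybounds}, and the choice of $T$ we then have
$\|U_T\|_V\le\eta/2+C\eta^{5/4}<\eta$ for small $\eta$. Hence
$\Phi(u_T)\le\|w_T\|_2$, and~\eqref{eq:energy} gives the first assertion. For the
second assertion we use $u=U+w$, the bound $\sup_{t\le T}\|U_t\|_V\le C$, and
\[
  \|w\|_{\C^{-\beta}}^q\le C\|w\|_{H^{1-\beta}}^q\le C\|w\|_2^{q-2}\|w\|_{H^1}^2 .
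\]
It then follows from~\eqref{eq:embed} and~\eqref{eq:energy}.
\end{proof}

\section{Pathwise estimates}
\label{sec:pathwise}

\subsection{Setting}
\label{sec:pathwise_setting}

Let $\beta\in(0,1/2)$ and $q=2/(1-\beta)$. Let $\mathcal X^\beta$ be the space of
triples $\OO=(O,O',O'')$ of divergence-free, mean-zero fields which belong to
$C([0,\infty);\C^{-\beta}\times C(\T^2;\R^2)\times\C^{1/2})$ and satisfy
$O''_0=0$. It carries the seminorms
\[
  \|\OO\|_{\beta,T}=\sup_{t\le T}\big(\|O_t\|_{\C^{-\beta}}+\|O'_t\|_\infty
  +\|O''_t\|_{\C^{1/2}}\big),\qquad T>0 .
\]
For $\OO\in\mathcal X^\beta$ and $v_0\in\C^{-\beta}$ consider the equation
\begin{equation}
\label{eq:v}
  v_t=e^{t\Delta}v_0+O''_t-\I\big[B(O,v)+B(v,O)+B(O'+v,O'+v)\big]_t .
\end{equation}
A solution on $[0,\theta]$ is a function
$v\in C([0,\theta];\C^{-\beta})\cap C((0,\theta];\C^{1/2})$ which
satisfies~\eqref{eq:v} and
\[
  \tn v_\theta=\sup_{0<t\le\theta}\big(\|v_t\|_{\C^{-\beta}}
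  +t^{(1+2\beta)/4}\|v_t\|_{\C^{1/2}}\big)<\infty .
\]
For a smooth finite dimensional noise $\tilde W$ define $\OO[\tilde W]$ by
\[
  O_t=\int_0^te^{(t-s)\Delta}\,d\tilde W_s,\qquad O'=-\I B(O,O),\qquad
  O''=-\I\big[B(O,O')+B(O',O)\big].
\]
If $u$ is the classical solution of the Navier-Stokes equations with noise
$\tilde W$ and initial value $u_0\in H^2$, then expanding $B(u,u)$ shows that
$v=u-O-O'$ solves~\eqref{eq:v} with $\OO=\OO[\tilde W]$ and $v_0=u_0$.

\subsection{Local solutions and a blow-up criterion}

\begin{lemma}
\label{lem:local}
In the setting of Section~\ref{sec:pathwise_setting}, equation~\eqref{eq:v} has a
unique maximal solution $v$, defined on an interval $[0,T^*)$, and the following
statements hold.
\begin{enumerate}[(i)]
\item If $T^*<\infty$, then $\int_0^{T^*}\|v_t\|_{\C^{-\beta}}^q\,dt=\infty$.
\item Let $(v_0^i,\OO^i)\to(v_0,\OO)$ in $\C^{-\beta}\times\mathcal X^\beta$ and let
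$\theta<T^*$. Then for large $i$ the corresponding solutions exist on
$[0,\theta]$, and they converge to $v$ in $C([0,\theta];\C^{-\beta})$.
\item If $(v_0,\OO)\in\C^{-\alpha}\times\mathcal X^\alpha$ for some
$\alpha\in(0,\beta)$, then the maximal solutions for the exponents $\alpha$ and
$\beta$ coincide.
\item For every $T>0$ there are $\varepsilon_0,C\in(0,\infty)$ with the following
property. If $\varepsilon\le\varepsilon_0$, $\|v_0\|_{\C^{-\beta}}\le\varepsilon$, and
$\|\OO\|_{\beta,T}\le\varepsilon^2$, then $T^*>T$ and
$\sup_{t\le T}\|O'_t+v_t-e^{t\Delta}v_0\|_\infty\le C\varepsilon^2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Let $\theta\le T$. Constants in this proof may depend on $T$. Put
$[f]_\theta=\sup_{0<t\le\theta}t^{\beta/2}\|f_t\|_\infty$. Splitting
$\sum_N\|P_Nf_t\|_\infty$ at $N=t^{-1/2}$ gives $[f]_\theta\le C\tn f_\theta$.
By~\eqref{eq:heat} and $\|B(f,g)\|_{\C^{-1}}\le C\|f\|_\infty\|g\|_\infty$ we have
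$\tn{e^{t\Delta}v_0}_\theta\le C\|v_0\|_{\C^{-\beta}}$ and
\begin{equation}
\label{eq:quad}
  \tn{\I B(f,g)}_\theta\le C\theta^{1/q}[f]_\theta[g]_\theta,
  \qquad
  \sup_{t\le\theta}\|\I B(f,g)_t\|_\infty\le C[f]_\theta[g]_\theta .
\end{equation}
Let $R=\|\OO\|_{\beta,T}\,\tn v_\theta$. By~\eqref{eq:P1}--\eqref{eq:P3},
\[
  \|B(O_s,v_s)\|_{\C^{-1-\beta}}+\|B^\circ(O_s,v_s)\|_{\C^{-1}}\le CRs^{-(1+2\beta)/4},
  \qquad
  \|B^\diamond(O_s,v_s)\|_{\C^{-1-2\beta}}\le CR .
\]
We use the bound on $B$ for the norm $\tn{\cdot}_\theta$ and the bounds on
$B^\circ$ and $B^\diamond$ for the supremum norm. With~\eqref{eq:heat} this yields
\begin{equation}
\label{eq:lin}
  \tn{\I B(O,v)}_\theta+\sup_{t\le\theta}\|\I B(O,v)_t\|_\infty
  \le C\theta^{(1-2\beta)/4}\,\|\OO\|_{\beta,T}\,\tn v_\theta .
\end{equation}
The same bound holds for $B(v,O)$.

By~\eqref{eq:quad} and~\eqref{eq:lin}, the right-hand side of~\eqref{eq:v} is a
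contraction on a ball of radius $C(1+\|v_0\|_{\C^{-\beta}}+\|\OO\|_{\beta,1})$ if
\begin{equation}
\label{eq:time}
  \theta\le c\,(1+\|v_0\|_{\C^{-\beta}})^{-q},
\end{equation}
where $c\in(0,1]$ depends only on $\beta$ and an upper bound for
$\|\OO\|_{\beta,1}$. The same estimates give uniqueness and locally Lipschitz
dependence on $(v_0,\OO)$. The equation can be restarted at any time $t$, with
initial value $v_t$ and with the triple
$s\mapsto(O_{t+s},O'_{t+s},O''_{t+s}-e^{s\Delta}O''_t)$. This gives the maximal
solution, and finitely many restarts give~(ii).

If $T^*<\infty$, then~\eqref{eq:time} applied at time $t<T^*$ shows that
$(1+\|v_t\|_{\C^{-\beta}})^q\ge c/(T^*-t)$, with $c>0$ independent of $t$. This
proves~(i).

A solution for the exponent $\alpha$ is also one for $\beta$. The solution for
$\beta$ is continuous in $\C^{1/2}$ on $(0,T^*)$, so by~(i) the solution for
$\alpha$ cannot cease to exist before $T^*$. This proves~(iii).

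Under the hypotheses of~(iv), \eqref{eq:quad} and~\eqref{eq:lin} with $\theta=T$
give a contraction on a ball of radius $C\varepsilon$. The supremum norm bounds
in~\eqref{eq:quad} and~\eqref{eq:lin} then give the asserted estimate.
\end{proof}

\section{Main result}
\label{sec:main}

\subsection{Setting}
\label{sec:main_setting}

Let $\kappa\in[0,1/2)$ and let $W$ be a noise as in
Section~\ref{sec:a_priori_setting}, so that~\eqref{eq:H1} holds. Suppose that for
every $\alpha\in(\kappa,1/2)$ the following two conditions hold.
\begin{enumerate}[(a)]
\item As $n\to\infty$ in $\D$, the triples $\OO[S_nW]$ converge almost surely in
$\mathcal X^\alpha$ to a limit $\OO=(O,O',O'')$.
\item For all $T,\varepsilon>0$ there are $C,c,\gamma\in(0,\infty)$ such that for all
$n,K\in\D$,
\[
  \P\big(\|\OO[(1-S_K)S_nW]\|_{\alpha,T}>\varepsilon\big)\le Ce^{-cK^\gamma}.
\]
\end{enumerate}
Let $\kappa<\alpha<\beta<1/2$ and $q=2/(1-\beta)$. By the solution of
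\begin{equation}
\label{eq:NS}
  du=[\Delta u-B(u,u)]\,dt+dW
\end{equation}
with initial value $u_0\in\C^{-\alpha}$ we mean the process $u=O+O'+v$ on
$[0,T^*)$, where $v$ is the unique maximal solution of~\eqref{eq:v} with
$v_0=u_0$.

\subsection{A priori bounds}

\begin{corollary}
\label{cor:uniform}
In the setting of Section~\ref{sec:main_setting} there are $\eta\in(0,1)$ and
$C,\vartheta\in(0,\infty)$ such that for all $n\in\D$, $u_0\in H^2$, $t\ge0$,
$m\ge1$ the solution $u$ of~\eqref{eq:un} satisfies
\begin{equation}
\label{eq:uniform}
  \big\|\mathcal N_{[t,t+1]}(u)\big\|_{L^m(\P)}
  \le C\big(e^{-t/2}\,\Phi(u_0)+m^\vartheta\big),
\end{equation}
where $\Phi$ is given by~\eqref{eq:Phi}.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:uniform}]
Let $T$ be the step size from Section~\ref{sec:a_priori}. By~\eqref{eq:embed} there
is a constant $C'$ such that $\|y\|_V<\eta$ implies
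$\|y\|_{\C^{-\beta}}\le C'\eta$. Suppose that
$\|\OO[W^\hi]\|_{\beta,T}\le(C'\eta)^2$. For small $\eta$, item~(iv) of
Lemma~\ref{lem:local} then gives
\[
  \sup_{t\le T}\|X_t\|_{\C^{-\beta}}\le C\eta,
  \qquad
  \sup_{t\le T}\|Z_t-X_t\|_\infty\le C\eta^2 ,
\]
with $C$ independent of $\eta$. We fix $\eta\le\eta_0$ so small that these bounds
imply $\G$. From now on constants may depend on $\eta$. By condition~(b) we have
$\P(\G^c)\le Ce^{-cK^\gamma}$, and we may suppose that $\gamma\le2(\alpha-\kappa)$.

Trigonometric polynomials are dense in $H^2$. For $u_0\in H^2$ we can therefore
choose a trigonometric polynomial $y$ with $\|y\|_V<\eta$ and
$\|u_0-y\|_2\le\Phi(u_0)+1$. For $j\in\N_0$ let $\Psi_j$ be the smallest
nonnegative number with
\begin{equation}
\label{eq:recursion}
  \Phi(u_{(j+1)T})\le e^{-T/2}\Phi(u_{jT})+\Psi_j,
  \qquad
  \mathcal N_{[jT,(j+1)T]}(u)\le C\Phi(u_{jT})+\Psi_j,
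\end{equation}
where $C$ is the constant of Proposition~\ref{prop:one_step}. That proposition
gives, with new constants,
\[
  \P(\Psi_0>CK^2)\le Ce^{-cK^\gamma}\qquad\text{for all }K\in\D,
\]
uniformly in $n$ and $u_0$. By the Markov property the same bound holds for
every $\Psi_j$. Hence $\|\Psi_j\|_{L^m(\P)}\le Cm^\vartheta$ with
$\vartheta=2/\gamma$. Iterating the first inequality in~\eqref{eq:recursion} yields
\[
  \Phi(u_{jT})\le e^{-jT/2}\Phi(u_0)+\sum_{i=0}^{j-1}e^{-(j-1-i)T/2}\,\Psi_i .
\]
Since $T\ge1$, two consecutive steps cover $[t,t+1]$. The second inequality
in~\eqref{eq:recursion} and Minkowski's inequality now give~\eqref{eq:uniform}.
\end{proof}

\subsection{Main result}

\begin{theorem}
\label{thm:main}
In the setting of Section~\ref{sec:main_setting} let $\Phi,C,\vartheta$ be as in
Corollary~\ref{cor:uniform}. Then the following statements hold.
\begin{enumerate}[(i)]
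\item For every $u_0\in\C^{-\alpha}$ the solution $u$ of~\eqref{eq:NS} is almost
surely global. If $u_0^n\in H^2$ and $u_0^n\to u_0$ in $\C^{-\alpha}$, then the
solutions $u^n$ of~\eqref{eq:un} with initial values $u^n_0$ converge almost
surely to $u$ in $\C^{-\alpha}$, locally uniformly in time.
\item The solution $u$ satisfies~\eqref{eq:uniform} for all $t\ge0$, $m\ge1$.
Almost surely we have $\sup_{t\ge2}(\log t)^{-\vartheta}\|u_t\|_{H^{-\beta}}<\infty$.
\item The solutions form a Feller Markov family on $\C^{-\alpha}$ which has an
invariant probability measure. There is $c>0$ such that every invariant
probability measure $\pi$ satisfies
$\int\exp\big(c\|f\|_{H^{-\beta}}^{1/\vartheta}\big)\,\pi(df)<\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u_0^n$ be as in~(i), for example $u_0^n=S_nu_0$. By upper semicontinuity,
$\limsup_n\Phi(u^n_0)\le\Phi(u_0)$. Condition~(a) and item~(ii) of
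Lemma~\ref{lem:local}, used with the exponent $\alpha$, show that almost surely
$u^n\to u$ in $\C^{-\alpha}$, locally uniformly on $[0,T^*)$. For every $t>0$,
Fatou's lemma and Corollary~\ref{cor:uniform} thus give
\[
  \E\int_0^{t\wedge T^*}\|u_s\|_{\C^{-\beta}}^q\,ds
  \le\liminf_{n\to\infty}\E\int_0^t\|u^n_s\|_{\C^{-\beta}}^q\,ds<\infty .
\]
The process $O+O'$ is locally bounded in $\C^{-\beta}$. Items~(i) and~(iii) of
Lemma~\ref{lem:local} therefore imply that $T^*=\infty$ almost surely. This
proves~(i).

A second application of Fatou's lemma shows that $u$
satisfies~\eqref{eq:uniform}. For integers $j\ge2$, Markov's inequality with
$m=2\log j$ gives
\[
  \P\Big(\mathcal N_{[j,j+1]}(u)>eC\big(\Phi(u_0)+(2\log j)^\vartheta\big)\Big)\le j^{-2}.
\]
The Borel-Cantelli lemma completes the proof of~(ii).

Let $\varphi\colon\C^{-\alpha}\to\R$ be bounded and continuous, and put
$\mathcal P_t\varphi(u_0)=\E[\varphi(u_t)]$. By~(i) and item~(ii) of
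Lemma~\ref{lem:local}, $\mathcal P_t\varphi$ is continuous. Let $\mathcal P^n_t$ be
the transition operators of~\eqref{eq:un}. By~(i) we have
$\mathcal P^n_t\varphi(f_n)\to\mathcal P_t\varphi(f)$ whenever $f_n\in H^2$ and
$f_n\to f$ in $\C^{-\alpha}$. We can thus pass to the limit in the identity
$\E[\varphi(u^n_{s+t})\,|\,\mathcal F_s]=\mathcal P^n_t\varphi(u^n_s)$. This proves
the Markov property.

Next choose $\kappa<\alpha'<\beta'<\alpha$ and apply~(ii) with these exponents and
$u_0=0$. We obtain
\[
  \sup_{t\ge1}\frac1t\int_0^t\E\big[\|u_s\|_{\C^{-\beta'}}\big]\,ds<\infty .
\]
The embedding of $\C^{-\beta'}$ into the separable Banach space $\C^{-\alpha}$ is
compact. Hence the time averages of the laws of $u_s$ are tight, and the
Krylov-Bogoliubov theorem yields an invariant probability measure.

Finally, let $\pi$ be any invariant probability measure, let $R>0$, and put
$\varphi(f)=(\|f\|_{H^{-\beta}}\wedge R)^m$. The reverse Fatou lemma and~(ii) give
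\[
  \int\varphi\,d\pi=\limsup_{t\to\infty}\int\mathcal P_t\varphi\,d\pi
  \le\int\limsup_{t\to\infty}\mathcal P_t\varphi\,d\pi\le(Cm^\vartheta)^m .
\]
We let $R\to\infty$ and sum the exponential series. This proves~(iii).
\end{proof}

\section{Examples}
\label{sec:examples}

\subsection{Setting}
\label{sec:example_setting}

Let $(\xi^k)_{k\in\Z^2\setminus\{0\}}$ be complex Brownian motions with
$\E|\xi^k_t|^2=t$ which are independent apart from the relation
$\xi^{-k}=\overline{\xi^k}$. By a symbol we mean a real sequence
$(\psi_k)_{k\ne0}$ with $\psi_{-k}=\psi_k$. For a symbol $\psi$ put
\[
  W^\psi_t(x)=\sum_{k\ne0}\psi_k\frac{ik^\perp}{|k|}e^{ik\cdot x}\,\xi^k_t,
  \qquad
  O^\psi_t(x)=\sum_{k\ne0}\psi_k\frac{ik^\perp}{|k|}e^{ik\cdot x}\,o_k(t),
\]
where $o_k(t)=\int_0^te^{-|k|^2(t-s)}\,d\xi^k_s$. Then
\begin{equation}
\label{eq:cov}
  0\le\E[o_k(t)o_l(s)]\le\mathbf 1_{\{k+l=0\}}|k|^{-2}.
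\end{equation}
The noise in~\eqref{eq:intro} corresponds to a constant multiple of the symbol
$|k|^\kappa$.

\subsection{An auxiliary lemma}

The next lemma is a routine Wiener chaos computation.

\begin{lemma}
\label{lem:chaos}
In the setting of Section~\ref{sec:example_setting} let $0<\lambda<\alpha<1/2$ and
$T>0$. Let $\psi^1,\psi^2,\psi^3$ be finitely supported symbols with
$|\psi^i_k|\le|k|^\lambda$, and put $O^i=O^{\psi^i}$ and $J=\I B(O^1,O^2)$. Then
\[
  \E\sup_{t\le T}\Big(\|O^1_t\|_{\C^{-\alpha}}+\|J_t\|_\infty
  +\|\I B(J,O^3)_t\|_{\C^{1/2}}+\|\I B(O^3,J)_t\|_{\C^{1/2}}\Big)^2\le C,
\]
where $C$ depends only on $\lambda,\alpha,T$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:chaos}]
We use the following criterion. Let $f$ be a spatially stationary random
trigonometric polynomial with $\hat f(0)=0$ which lies in the Wiener chaos of
order at most three, and suppose that $\E|\hat f(k)|^2\le|k|^{2\gamma-2}$. Then
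$\E|P_Nf(x)|^2\le CN^{2\gamma}$. Gaussian hypercontractivity and Bernstein's
inequality thus bound $f$ in $L^m(\P;\C^{-\gamma-\varepsilon})$ for all $m<\infty$
and $\varepsilon>0$.

For $\varepsilon\in(0,1)$ we have
$\E|o_k(t)-o_k(s)|^2\le C|t-s|^\varepsilon|k|^{2\varepsilon-2}$. The criterion and
Kolmogorov's continuity theorem therefore bound all moments of
$\sup_{t\le T}\|O^i_t\|_{\C^{-\alpha}}$.

Since $0<\lambda<1/2$, for $l\ne0$ we have
\begin{equation}
\label{eq:conv}
  \sum_{k_1+k_2=l}|k_1|^{2\lambda-2}|k_2|^{2\lambda-2}\le C|l|^{4\lambda-2}.
\end{equation}
By~\eqref{eq:cov} and Wick's formula, the $l$-th Fourier coefficient of
$B(O^1_t,O^2_t)$ thus has second moment at most $C|l|^{4\lambda}$. The criterion
bounds $B(O^1,O^2)$ in $L^m(\Omega\times[0,T];\C^{-1-2\alpha})$ for all $m<\infty$.
By~\eqref{eq:heat} and H\"older's inequality in time, all moments of
$\sup_{t\le T}\|J_t\|_\infty$ are bounded.

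Since $3/2+\alpha<2$, it remains for the same reason to bound $B(J_t,O^3_t)$ and
$B(O^3_t,J_t)$ in $L^m(\P;\C^{-1-\alpha})$, uniformly in $t\le T$. For the
$B^\diamond$-parts this follows from~\eqref{eq:P2}. The $k$-th Fourier coefficient
of either $B^\circ$-part has the form
\[
  \sum_{k_1+k_2+k_3=k}\psi^1_{k_1}\psi^2_{k_2}\psi^3_{k_3}\,a(k_1,k_2,k_3)
  \int_0^te^{-|l|^2(t-s)}\,o_{k_1}(s)\,o_{k_2}(s)\,o_{k_3}(t)\,ds ,
\]
where $l=k_1+k_2$. The deterministic coefficient satisfies $|a|\le C|k||l|$. It
vanishes unless $|l|/16\le|k_3|\le16|l|$, which forces $l\ne0$ and $|k|\le17|l|$.
By~\eqref{eq:cov} and~\eqref{eq:conv}, the component in the third chaos has
second moment at most
\[
  C|k|^2\sum_{|l|\ge|k|/17}|l|^{-2}\,|l|^{4\lambda-2}\,|l|^{2\lambda-2}
  \le C|k|^{6\lambda-2}\le C|k|^{2\lambda}.
\]
The component in the first chaos arises from the pairings $k_3=-k_1$ and
$k_3=-k_2$. Its $L^2(\P)$-norm is at most
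\[
  C|k|\,|k|^{\lambda-1}\sum_{k_3\ne0}|k_3|^{-1}|k_3|^{2\lambda-2}\le C|k|^\lambda .
\]
The criterion with $\gamma=1+\lambda$ gives the required bound.
\end{proof}

\subsection{Global solutions for noise rougher than space-time white noise}

\begin{corollary}
\label{cor:final}
In the setting of Section~\ref{sec:example_setting} let $\nu\in(0,\infty)$,
$0\le\kappa<\alpha<\beta<1/2$, and let $\phi$ be a symbol with
$\sup_k|k|^{-\kappa}|\phi_k|<\infty$. Then the conclusions of
Theorem~\ref{thm:main} hold for the equation
\[
  du=[\nu\Delta u-B(u,u)]\,dt+dW^\phi ,
\]
with $e^{-t/2}\,\Phi(u_0)$ in~\eqref{eq:uniform} replaced by
$e^{-\nu t/2}\,\Phi(u_0/\nu)$. In particular, equation~\eqref{eq:intro} is globally
well-posed in $\C^{-\alpha}$, satisfies a bound of the
form~\eqref{eq:intro_bound}, and has an invariant probability measure.
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor:final}]
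The substitution $u_t\mapsto\nu^{-1}u_{t/\nu}$ leads to viscosity one and the
symbol $\nu^{-3/2}\phi$. We may thus suppose that $\nu=1$, and we verify the
hypotheses of Section~\ref{sec:main_setting}.

In real form, the coefficients $\sigma_j$ of $W^\phi$ are, up to sign, the fields
$\sqrt2\,\phi_k\frac{k^\perp}{|k|}\cos(k\cdot x)$ and
$\sqrt2\,\phi_k\frac{k^\perp}{|k|}\sin(k\cdot x)$, with $k$ in a half lattice.
This gives~\eqref{eq:H1}.

Let $\alpha'\in(\kappa,1/2)$ be arbitrary and choose $\lambda\in(\kappa,\alpha')$. For
$|k|\ge K$ we have $|\phi_k|\le CK^{\kappa-\lambda}|k|^\lambda$. The three components
of $\OO[W^\psi]$ are linear, quadratic, and cubic in $\psi$.
Lemma~\ref{lem:chaos} and multilinearity therefore give
\begin{align*}
  \E\big[\|\OO[S_{2n}W^\phi]-\OO[S_nW^\phi]\|_{\alpha',T}^2\big]
  &\le Cn^{2(\kappa-\lambda)},\\
  \E\big[\|\OO[(1-S_K)S_nW^\phi]\|_{\alpha',T}^2\big]
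  &\le CK^{2(\kappa-\lambda)}.
\end{align*}
The square root of the first bound is summable over $n\in\D$, which proves
condition~(a).

For condition~(b) we use that a random variable $G$ with values in a separable
Banach space which lies in the Wiener chaos of order at most three satisfies
$\|G\|_{L^m(\P)}\le Cm^{3/2}\|G\|_{L^2(\P)}$ for all $m\ge2$, with a universal
constant $C$ (see, e.g., Appendix~D in Friz \& Victoir~\cite{FV}). Together with
the second bound and Markov's inequality, this proves condition~(b) with
$\gamma=2(\lambda-\kappa)/3$. The assertion now follows from
Theorem~\ref{thm:main}.
\end{proof}

\end{document}
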